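\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\eps}{\varepsilon}

\title{Complete metrics without conjugate points\\ are geodesically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two complete Riemannian metrics with the same unparametrized geodesics have the same Levi-Civita connection as soon as one of them has no conjugate points. We then extend the fundamental theorem of affine geometry to all complete simply connected manifolds without conjugate points, in particular to all Hadamard manifolds: in dimension at least two, a bijection that takes geodesics onto geodesics is an affine diffeomorphism. Continuity of the bijection is not assumed.
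\end{abstract}

\section{Introduction}
\subsection{Definitions and results}

All manifolds below are connected, smooth and without boundary, and all metrics are smooth and Riemannian. Two metrics on one manifold are \emph{geodesically equivalent} if their geodesics agree up to reparametrization, and \emph{affine equivalent} if they share the Levi-Civita connection. A metric has \emph{no conjugate points} if no nonzero Jacobi field vanishes twice. Metrics of nonpositive sectional curvature have this property.

\begin{Th}\label{th1}
Let $g$ and $\bar g$ be complete geodesically equivalent metrics on $M^n$, $n\ge2$. If $g$ has no conjugate points, then $g$ and $\bar g$ are affine equivalent.
\end{Th}

We need no compactness, curvature bound or growth condition, and we assume nothing about the conjugate points of $\bar g$. Both metrics must be complete, as the Euclidean and the Beltrami--Klein metrics on the open ball show.

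Our second theorem treats geodesics as mere sets of points. A \emph{line} of a complete manifold is the image of a nonconstant geodesic defined on $\R$; it is not required to be minimizing. A diffeomorphism is \emph{affine} if it preserves the Levi-Civita connections.

\begin{Th}\label{th2}
Let $M^n$, $n\ge2$, be complete, simply connected and without conjugate points, and let $N$ be any complete Riemannian manifold. If a bijection $f:N\to M$ takes every line onto a line, then $f$ is an affine diffeomorphism.
\end{Th}

For $N=M=\R^n$ this is the fundamental theorem of affine geometry. The two theorems have the following consequences.

\begin{Cor}\label{cor1}
If the manifold $M$ in Theorem \ref{th2} has irreducible holonomy, then $f$ is a homothety. If in addition $N=M$, then $f$ is an isometry.
\end{Cor}

\begin{Cor}\label{cor2}
Let $N$ and $M$ be complete manifolds of dimension $n\ge2$, not necessarily simply connected, and let $M$ have no conjugate points. Then every homeomorphism $N\to M$ that takes minimizing segments onto geodesic segments is an affine diffeomorphism. In particular, every projective transformation of $M$ is affine.
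\end{Cor}

\begin{Rem}
In Theorem \ref{th1} it is not enough that one point has no conjugate points. The vertex of the paraboloid $z=x^2+y^2$ is such a point. In polar coordinates, the metric of the paraboloid is the first of the metrics
$$
g=(1+4r^2)\,dr^2+r^2d\vartheta^2,\qquad
\bar g=\frac{1+4r^2}{(1+r^2)^2}\,dr^2+\frac{r^2}{1+r^2}\,d\vartheta^2 .
$$
They are complete and geodesically equivalent, but not affine equivalent.
\end{Rem}

\subsection{History and motivation}

That the lines of Euclidean space determine its affine structure goes back to von Staudt; the role of continuity was clarified by Darboux \cite{Darboux}. The corresponding statement for hyperbolic space can be found in Jeffers \cite{Jeffers}. More recently, line-preserving bijections were determined for flat tori by Shulkin and van Limbeek \cite{SvL}, for strictly convex Hilbert geometries by Roy Chowdhury \cite{RC}, and for the Thurston geometries by Dickmann, Lideros and Narayanan \cite{DLN}. In dimension two, automatic continuity of collineations belongs to the theory of topological planes, see Salzmann \cite{Salzmann}.

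The classical proofs in higher dimensions use planes, and a general Hadamard manifold of dimension $\ge 3$ contains no totally geodesic surface. Shulkin and van Limbeek asked whether line-preserving bijections of closed nonpositively curved manifolds are affine. Theorem \ref{th2} solves this problem for simply connected manifolds, with the curvature assumption weakened to the absence of conjugate points. We make no claim about discontinuous bijections of closed manifolds.

Even for diffeomorphisms the problem is nontrivial, since Levi-Civita \cite{LC} found many local examples of geodesically equivalent metrics. The known global results are of three kinds.

For \emph{closed} manifolds, Matveev \cite{M03} proved that geodesically equivalent metrics are proportional if the manifold carries a metric of negative curvature. For closed manifolds of nonpositive curvature, Theorem \ref{th1} follows from the Bochner technique, see \cite[Proposition 6.6]{HMS}. Versions of this technique for noncompact manifolds, such as \cite{St,ST}, require integrability assumptions.

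For \emph{self-maps} of complete manifolds of nonconstant curvature, the affine group has index at most two in the projective group \cite{M16}; see also \cite{M07,Zeghib}. Corollary \ref{cor2} says that the index is one if there are no conjugate points.

For \emph{pairs of complete metrics}, the closest result is that of Kiosak and Matveev \cite{KM}: if $n\ge 3$ and one metric is Einstein, then the two are affine equivalent or have constant positive curvature. We know of no earlier proof of Theorem \ref{th1} or of Theorem \ref{th2} even for Hadamard manifolds of pinched negative curvature.

Our proof of Theorem \ref{th1} is built on the main idea of \cite{KM}, which is as follows. Along a geodesic of $g$, the natural parameter of $\bar g$ is $\int dt/p$ for a certain positive function $p$, so completeness makes this integral diverge. On the other hand, the Einstein condition forces a linear equation, $\dddot p=4K\dot p$ with constant $K$ for a unit speed geodesic. For $K\ge0$ no nonconstant positive solution makes the integral diverge at both ends.

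This equation is satisfied by the squares of solutions of the Jacobi equation $\ddot\jmath=K\jmath$. For an arbitrary metric we use the Jacobi equation itself in its place. Instead of solving it, we estimate the integral by means of the absence of conjugate points.

\section{Proof of Theorem \ref{th1}}
\subsection{Schema of the proof}

The pair $g,\bar g$ is encoded in a positive definite operator field $A$, with eigenvalues $\rho_1\le\dots\le\rho_n$, such that $p=\det A$; this is recalled in Section \ref{standard}. In Section \ref{local} we construct from $A$ a Jacobi field along every geodesic. It shows that $\int^\infty dt/\rho_n$ converges along suitable geodesics, unless the metrics are affine equivalent. This contradicts completeness of $\bar g$ provided $\rho_1$ stays away from zero. In Section \ref{smallest} we prepare the required bound on $\rho_1$, and in Section \ref{end1} we conclude.

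\subsection{Standard formulas}\label{standard}

Norms, covariant derivatives and the curvature $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ refer to $g$. Put
$$
\phi=\frac1{2(n+1)}\log\frac{\det\bar g}{\det g},\qquad
A^i_j=e^{2\phi}\,\bar g^{i\alpha}g_{\alpha j},\qquad
\Lambda=\tfrac12\operatorname{grad}\tr A .
$$
The operator $A$ is self-adjoint and positive definite, and $\det A=e^{-2\phi}$. Its eigenvalues $0<\rho_1\le\dots\le\rho_n$ are continuous functions on $M$.

For geodesically equivalent metrics in any dimension $n\ge2$, the following formulas of Levi-Civita and Sinjukov hold (see \cite{Sinjukov}, \cite[Section 2.2]{KM} or \cite{M16}):
\begin{align}
\bar\nabla_XY&=\nabla_XY+d\phi(X)Y+d\phi(Y)X, \label{conn}\\
(\nabla_XA)Y&=g(X,Y)\Lambda+g(\Lambda,Y)X, \label{basic}
\end{align}
and $\Lambda=-A\operatorname{grad}\phi$. So the metrics are affine equivalent if and only if $\Lambda\equiv0$.

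Let $\gamma$ be a unit speed geodesic of $g$. By \eqref{conn}, the $\bar g$-arclength $\tau$ on $\gamma$ satisfies $\dot\tau=\const\cdot e^{2\phi}=\const/\det A$. If both metrics are complete, then
\begin{equation}\label{diverge}
\int_0^\infty\frac{dt}{\det A(\gamma(t))}=\infty .
\end{equation}
Indeed, otherwise $\tau$ is bounded and $\gamma(t)$ converges to a point as $t\to\infty$. Then $\dot\tau$ has a positive limit, which is impossible for bounded $\tau$.

\subsection{The Jacobi field of a pair of geodesically equivalent metrics}\label{local}

Let $\gamma$ be a unit speed geodesic and $v=\dot\gamma$. Denote by $A_v$ the self-adjoint operator on $v^\perp$ defined by $g(A_vY,Z)=g(AY,Z)$ for $Y,Z\perp v$, and put
$$
J=Av-g(Av,v)\,v .
$$

\begin{Lemma}\label{jacobi}
Along $\gamma$ the following holds.
\begin{itemize}
\item[(a)] The eigenvalues $c_1\le\dots\le c_{n-1}$ of $A_v$ are constant, and $\rho_i\le c_i\le\rho_{i+1}$.
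\item[(b)] $J$ is a Jacobi field, and $J'=\Lambda-g(\Lambda,v)v$.
\item[(c)] $|J|^2\le c_{n-1}\,\rho_n$.
\end{itemize}
\end{Lemma}

\begin{Rem}
Part (a) is a form of the integrals of Matveev and Topalov \cite{MT}. It is classical that integrals of the geodesic flow generate Jacobi fields; for Liouville manifolds such fields were studied by Itoh and Kiyohara \cite{IK}.
\end{Rem}

\noindent{\bf Proof of Lemma \ref{jacobi}.}
Let $Y,Z$ be parallel fields orthogonal to $v$. By \eqref{basic},
$$
\tfrac{d}{dt}\,g(AY,Z)=0,\qquad \tfrac{d}{dt}\,g(Av,Y)=g(\Lambda,Y).
$$
The first formula and Cauchy's interlacing theorem give (a). The second gives the formula for $J'$, and hence $g(J'',Y)=g(\nabla_v\Lambda,Y)$.

Differentiating \eqref{basic} and using the Ricci identity, we get
$$
R(Y,v)Av-AR(Y,v)v=\nabla_Y\Lambda+g(\nabla_Y\Lambda,v)\,v-g(\nabla_v\Lambda,v)\,Y .
$$
We take the scalar product with $v$. Since $\Lambda$ is a gradient, the result is
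$$
-2g(R(Av,v)v,Y)=2g(\nabla_v\Lambda,Y).
$$
Thus $J''+R(J,v)v=0$, which proves (b).

Finally, the Cauchy--Schwarz inequality for the form $g(A\,\cdot,\cdot)$ gives
$$
|J|^4=g(Av,J)^2\le g(Av,v)\,g(A_vJ,J)\le\rho_n\,c_{n-1}|J|^2,
$$
and (c) follows. \qed

\medskip
The next lemma is known; it essentially goes back to Green \cite{Green}.

\begin{Lemma}\label{green}
Let $\gamma:\R\to M$ be a geodesic without conjugate points, and let $J$ be a normal Jacobi field along it with $J(0)=0$, $J'(0)\ne0$. Then $\int_1^\infty|J|^{-2}dt<\infty$.
\end{Lemma}

\noindent{\bf Proof.}
The index form $Q(X,Y)=\int\bigl(g(X',Y')-g(R(X,\dot\gamma)\dot\gamma,Y)\bigr)dt$ is nonnegative on compactly supported piecewise smooth normal fields, and $J(t)\neq0$ for $t>0$. For $T>1$ put $S=\int_1^T|J|^{-2}dt$ and $Y=\eta J$, where
$$
\eta=1\ \text{ on }[0,1],\qquad
\eta(t)=S^{-1}\!\int_t^T|J|^{-2}\ \text{ on }[1,T],\qquad
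\eta=0\ \text{ elsewhere}.
$$
The field $Y$ is continuous, and integration by parts gives $Q(Y,Y)=\int_1^T\dot\eta^2|J|^2dt=1/S$.

Fix a smooth normal field $W$ supported in $(-1,1)$ with $W(0)=J'(0)$. Then $Q(Y,W)=-|J'(0)|^2$. The Cauchy--Schwarz inequality for $Q$ yields $S\le Q(W,W)/|J'(0)|^4$, and this bound does not depend on $T$. \qed

\begin{Cor}\label{converge}
Let $g$ be complete and without conjugate points. Suppose that $\dot\gamma(0)$ is a unit eigenvector of $A$ and that $\Lambda(\gamma(0))\notin\R\dot\gamma(0)$. Then
\begin{equation}\label{conv}
\int_0^\infty\frac{dt}{\rho_n(\gamma(t))}<\infty .
\end{equation}
\end{Cor}

\noindent{\bf Proof.}
By Lemma \ref{jacobi}, the Jacobi field $J$ satisfies $J(0)=0$, $J'(0)\ne0$, and $1/\rho_n\le c_{n-1}|J|^{-2}$ for $t>0$. We apply Lemma \ref{green}. \qed

\subsection{The smallest eigenvalue}\label{smallest}

In this section $g$ is complete and $\rho_1$ is not constant. Any two points $x,y$ are joined by a geodesic, so Lemma \ref{jacobi}(a) gives $\rho_1(x)\le\rho_2(y)$; this ordering is known from \cite{M03}. Therefore
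\begin{equation}\label{order}
m:=\sup_M\rho_1\le\rho_2\quad\text{everywhere on }M .
\end{equation}
On the nonempty open set $U=\{\rho_1<m\}$ the eigenvalue $\rho_1$ is simple, and hence smooth.

Let $\hat U\to U$ be the double cover whose points are the unit eigenvectors of $A$ for $\rho_1$. On $\hat U$ we have a unit eigenvector field $\nu$ and the dual 1-form $\nu^\flat$. We put
$$
\Pi=\prod_{j=2}^n(\rho_j-\rho_1)>0,\qquad \theta=\Pi^{-1/2}\nu^\flat,\qquad E=\Pi^{1/2}\nu .
$$
These objects are smooth, and $\theta(E)=1$. The form $\theta$ is essentially the differential of a coordinate in Levi-Civita's normal form, but we do not need that normal form.

\begin{Lemma}\label{theta}
\begin{itemize}
\item[(a)] $d\rho_1=2g(\Lambda,\nu)\,\nu^\flat$ and $d\theta=0$.
\item[(b)] If the interval of definition of a maximal trajectory of $E$ has a finite end, then $\rho_1\to m$ at this end.
\end{itemize}
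\end{Lemma}

\noindent{\bf Proof.}
Let $B$ be the inverse of $A-\rho_1$ on $\nu^\perp$, extended by $B\nu=0$, and let $\beta=g(B\Lambda,\cdot)$. We differentiate $A\nu=\rho_1\nu$ and use \eqref{basic}. The component along $\nu$ gives the formula for $d\rho_1$. The orthogonal component gives
$$
\nabla_X\nu=-g(X,\nu)\,B\Lambda-g(\Lambda,\nu)\,BX .
$$
Since $B$ is self-adjoint, $d\nu^\flat=\beta\wedge\nu^\flat$.

Let $Y\perp\nu$, so that $Y(\rho_1)=0$. For a constant $s<\rho_1$,
$$
Y\Bigl(\log\prod_{j\ge2}(\rho_j-s)\Bigr)=Y\bigl(\log\det(A-s)\bigr)
=\tr\bigl((A-s)^{-1}\nabla_YA\bigr)=2g\bigl((A-s)^{-1}Y,\Lambda\bigr).
$$
Letting $s$ tend to the value of $\rho_1$ at the given point, we get $Y(\log\Pi)=2\beta(Y)$. Hence $d\log\Pi\wedge\nu^\flat=2\,d\nu^\flat$, which means that $d\theta=0$.

For every $k\geq 1$, equation \eqref{basic} gives $\nu(\tr A^k)=2k\rho_1^{k-1}g(\Lambda,\nu)=\nu(\rho_1^k)$. So $\rho_2,\dots,\rho_n$ are constant along each trajectory of $E$, and $|E|^2\le\rho_2\cdots\rho_n$ is bounded along it. By completeness, the projection of the trajectory to $M$ has a limit at a finite end. By maximality, this limit does not lie in $U$. This proves (b). \qed

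\begin{Lemma}\label{below}
Let $\gamma:[0,\infty)\to\hat U$ be a smooth curve on which $\rho_1\le c<m$. If the function $s(t)=\int_0^t\theta(\dot\gamma)$ is bounded, then $\inf_t\rho_1(\gamma(t))>0$.
\end{Lemma}

\noindent{\bf Proof.}
Let $\Phi_u$ be the local flow of $E$. It preserves $\theta$, since $d\theta=0$ and $\theta(E)=1$. Put
$$
F(t,u)=\Phi_{u-s(t)}(\gamma(t)),\qquad h(t,u)=\rho_1(F(t,u)).
$$
For fixed $t$, these are defined for $u$ in a maximal open interval $D_t\ni s(t)$, and the set $\{(t,u):u\in D_t\}$ is open in $[0,\infty)\times\R$. We have $\theta(\partial_tF)=\theta(\dot\gamma)-\dot s=0$. Since $d\rho_1$ is a multiple of $\theta$, it follows that $\partial_th=0$.

Fix $T$ and put $u=s(T)$. We claim that $u\in D_t$ for all $t\in[0,T]$. Otherwise there is a largest $t_*<T$ with $u\notin D_{t_*}$. Choose $t_1\in(t_*,T]$ such that $s(t_*)\in D_t$ for all $t\in[t_*,t_1]$, and let $I$ be the closed interval between $s(t_*)$ and $u$.

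For $t\in(t_*,t_1]$ we have $I\subset D_t$, and so $h(t,\cdot)=h(t_1,\cdot)\le m'$ on $I$ for some constant $m'<m$. By continuity, $h(t_*,\cdot)\le m'$ on $I\cap D_{t_*}$. But $I$ contains an end of $D_{t_*}$, and this contradicts Lemma \ref{theta}(b). The claim is proved.

Consequently $s(T)\in D_0$ and $\rho_1(\gamma(T))=h(0,s(T))$ for all $T$. By Lemma \ref{theta}(b), the set $\{u\in D_0: h(0,u)\le c\}$ is closed in $\R$. It contains the values of the bounded function $s$. So these values lie in a compact subset of $D_0$, on which $h(0,\cdot)$ has a positive minimum. \qed

\subsection{End of the proof of Theorem \ref{th1}}\label{end1}

Suppose that $\Lambda\not\equiv0$. It is enough to find a unit speed geodesic $\gamma$ that satisfies \eqref{conv} and along which $\rho_1\ge\delta>0$ for $t\ge0$. Indeed, then $\det A\ge\delta^{n-1}\rho_n$ along $\gamma$, and \eqref{conv} contradicts \eqref{diverge}.

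\emph{Case 1: $\rho_1$ is constant.} Take a point where $\Lambda\ne0$. Since $n\ge2$, some unit eigenvector of $A$ at this point is not proportional to $\Lambda$. By Corollary \ref{converge}, the geodesic with this initial vector is as required.

\emph{Case 2: $\rho_1$ is not constant.} There is a point $x\in U$ where $d\rho_1\ne0$. Otherwise $\rho_1$ would be constant on a component of $U$, which would then be open and closed in $M$. By Lemma \ref{theta}(a), $g(\Lambda,\nu)\ne0$ at $x$. Let $\gamma$ start at $x$ in the direction of a unit eigenvector orthogonal to $\nu$. By Corollary \ref{converge} it satisfies \eqref{conv}.

For this geodesic $c_1=\rho_1(x)<m$. By Lemma \ref{jacobi}(a), $\rho_1\le c_1$ along $\gamma$. So $\gamma$ stays in $U$, and we lift it to $\hat U$.

For $v=\dot\gamma$, the number $\det(A_v-\rho_1)$ is a diagonal cofactor of $A-\rho_1$ in an orthonormal basis containing $v$. The adjugate of $A-\rho_1$ is $\Pi\,\nu\otimes\nu^\flat$. Hence
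$$
\Pi\,g(v,\nu)^2=\prod_{j=1}^{n-1}(c_j-\rho_1)\le c_1\cdots c_{n-1}.
$$
By \eqref{order}, $\rho_j-\rho_1\ge(1-c_1/m)\rho_j$ along $\gamma$ for $j\ge2$. So $\Pi\ge(1-c_1/m)^{n-1}m^{n-2}\rho_n$, and
$$
|\theta(\dot\gamma)|=\frac{|g(v,\nu)|}{\sqrt\Pi}\le\frac{\sqrt{c_1\cdots c_{n-1}}}{\Pi}\le\frac{\const}{\rho_n}.
$$
By \eqref{conv}, the function $\int_0^t\theta(\dot\gamma)$ is bounded. Lemma \ref{below} now gives the required lower bound for $\rho_1$. \qed

\section{Proof of Theorem \ref{th2}}

We show that $f$ is continuous, then that it is smooth, and finally apply Theorem \ref{th1}. For continuity we adapt the idea of Darboux: the order of the real numbers is determined by incidence, because squares are nonnegative. We carry out a projective construction of a quadric at a very small scale in $M$. The absence of conjugate points lets us control the lines of this construction along their whole length.

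By the Hadamard--Cartan theorem, all exponential maps of $M$ are diffeomorphisms. So every geodesic of $M$ is minimizing, and two distinct points lie on exactly one line, which depends continuously on them.

Points are \emph{collinear} if they lie on a common line. Any two points of $N$ are collinear, by the Hopf--Rinow theorem. It follows that three points of $N$ are collinear if and only if their images are. Also $\dim N\geq 2$, since $M$ is neither a point nor a line.

A \emph{convex ball} will mean a small open ball in which any two points are joined by exactly one geodesic segment lying in the ball; this segment is minimizing and depends smoothly on its ends.

\subsection{Three lemmas on pencils of lines}

Fix $o\in M$. We identify $T_oM$ with Euclidean $\R^n$ and use normal coordinates centered at $o$.

\begin{Lemma}\label{angle}
Let $x_k\to o$ and $y_k\ne o$, and suppose that $d(o,x_k)/d(o,y_k)\to0$. Let $u_k$ and $w_k$ be the unit vectors at $o$ and at $x_k$ that point to $y_k$. Then $u_k-w_k\to0$.
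\end{Lemma}

\noindent{\bf Proof.}
Choose $h_k$ with $0<h_k\le d(o,y_k)$, $h_k\to0$ and $d(o,x_k)/h_k\to0$. Put $a_k=\exp_o(h_ku_k)$ and $b_k=\exp_{x_k}(-h_kw_k)$. Since all geodesics are minimizing,
$$
d(a_k,y_k)=d(o,y_k)-h_k,\qquad d(b_k,y_k)=d(x_k,y_k)+h_k .
$$
Therefore $d(a_k,b_k)\ge2h_k-d(o,x_k)$. On the other hand, in normal coordinates we see that $d(a_k,b_k)/h_k-|u_k+w_k|\to0$. Since $|u_k|=1$ and $|w_k|\to1$, the claim follows. \qed

\medskip
We add the hyperplane at infinity to $\R^n$, so that $\R^n\subset\RP^n$. For $\eps>0$ define the diffeomorphism $\Psi_\eps:\R^n\to M$ by $\Psi_\eps(\xi)=\exp_o(\eps\xi)$.

\begin{Lemma}\label{limit}
Let $q\in\R^n$ and $\eps_k\to0$, and let $\xi_k,\eta_k\in\R^n$ converge in $\RP^n$ to $\xi,\eta$. If $\Psi_{\eps_k}(q)$, $\Psi_{\eps_k}(\xi_k)$, $\Psi_{\eps_k}(\eta_k)$ are collinear for all $k$, then $q,\xi,\eta$ lie on a projective line.
\end{Lemma}

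\noindent{\bf Proof.}
Let $w_k$ be a unit vector at $x_k=\Psi_{\eps_k}(q)$ tangent to a line through the three points. We may assume that $w_k\to w$. We show that $\xi$ lies on the projective closure of $q+\R w$; the same argument applies to $\eta$.

If $\xi\in\R^n$, this holds because the metrics $\eps^{-2}\Psi_\eps^*g$ converge smoothly to the Euclidean metric on compact sets. If $\xi$ is at infinity, then $|\xi_k|\to\infty$, and Lemma \ref{angle} applies to $y_k=\Psi_{\eps_k}(\xi_k)$. It shows that $\xi_k/|\xi_k|$ can accumulate only at $\pm w$. \qed

\medskip
The third lemma replaces the central projection onto a line. It holds on any $n$-manifold.

\begin{Lemma}\label{chain}
Let $\ell$ be a regular curve through a point $x$. Let $V_1,\dots,V_{n-1}$ be vector fields whose values at $x$ span a complement to $T_x\ell$. Then every point $y$ near $x$ is joined to $\ell$ by a unique chain of short arcs of trajectories of $V_1,\dots,V_{n-1}$, taken in this order. The endpoint $\pi(y)\in\ell$ depends smoothly on $y$, and $d_x\pi$ is the linear projection onto $T_x\ell$ along $V_1,\dots,V_{n-1}$.
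\end{Lemma}

\noindent{\bf Proof.}
Let $\Phi^i$ be the flow of $V_i$. We apply the inverse function theorem to the map $(s,t_1,\dots,t_{n-1})\mapsto\Phi^1_{t_1}\circ\dots\circ\Phi^{n-1}_{t_{n-1}}(\ell(s))$. \qed

\medskip
We call $\pi$ the \emph{chain projection} onto $\ell$ along $V_1,\dots,V_{n-1}$. We will use it for \emph{radial fields}, that is, for the gradients of the distances from given points.

\subsection{Collinearity defines arbitrarily small neighborhoods}

Consider a finite list of triples, each made of variables $x,y_1,\dots,y_r$ and of fixed points of the manifold. The set of all $x$ for which $y_1,\dots,y_r$ can be chosen so that all these triples are collinear will be called \emph{constructible}. A finite intersection of constructible sets is constructible.

\begin{Lemma}\label{small}
For every $o\in M$ and $\delta>0$, the ball of radius $\delta$ around $o$ contains a constructible set that has $o$ as an interior point.
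\end{Lemma}

\noindent{\bf Proof.}
Choose affinely independent points $q_0,\dots,q_n\in\R^n$ with $q_0+q_1+q_2=0$. We use the barycentric coordinates of this simplex as homogeneous coordinates $X_0,\dots,X_n$ on $\RP^n$. The origin is then $[1:1:1:0:\dots:0]$.

Let $\ell_0$ and $\ell_2$ be the projective lines that join the origin to $q_0$ and to $q_2$. They consist of the points $[a:b:b:0:\dots:0]$ and $[a:a:b:0:\dots:0]$, respectively. For $i=0,1,2$ let $Z_i$ be the projective span of the $n-1$ points
\begin{equation}\label{list}
q_i,\ q_3,\ \dots,\ q_n .
\end{equation}
The line $\ell_0$ is disjoint from $Z_2$, and the line $\ell_2$ is disjoint from $Z_0$ and from $Z_1$.

Given $\eps$, we identify $\R^n$ with $M$ by $\Psi_\eps$. The finite parts of $\ell_0$ and $\ell_2$ become lines of $M$, because they pass through the origin. We write $y\to_iy'$ if there are points $y=y_0,y_1,\dots,y_{n-1}=y'$ such that, for each $j$, the points $y_{j-1},y_j$ are collinear in $M$ with the $j$-th point of the list \eqref{list}. Let $S_\eps$ be the set of all $x\in M$ for which there exist $z\in M$, $w\in\ell_0$ and $w'\in\ell_2$ such that
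\begin{equation}\label{system}
q_1,x,z\ \text{ are collinear},\qquad z\to_2w,\qquad w\to_1w',\qquad z\to_0w' .
\end{equation}
This set is constructible.

\emph{Step 1: $o$ is an interior point of $S_\eps$.}
Let $\pi_i$ be the chain projection near $o$ along the radial fields of the points \eqref{list}. Its target is $\ell_0$ for $i=2$, and $\ell_2$ for $i=0,1$. Lines through $o$ are straight in our coordinates. So, by Lemma \ref{chain}, $\pi_i$ has the same differential at $o$ as the central projection $P_i$ from $Z_i$ onto the same line. Omitting the zero coordinates, we have
$$
P_2(X)=[X_0:X_1:X_1],\qquad P_1(X)=[X_0:X_0:X_2],\qquad P_0(X)=[X_1:X_1:X_2].
$$
We use $X_2/X_0$ as a coordinate on $\ell_2$. Then the function $G=\pi_1\circ\pi_2-\pi_0$ vanishes at $o$, and has the same differential there as $X_1/X_0-X_2/X_1$.

On the line $[1:t:1:0:\dots:0]$ that joins $o$ to $q_1$, the latter function equals $t-1/t$. Its derivative at $t=1$ is not zero. So $\{G=0\}$ is a hypersurface through $o$ transversal to the radial field of $q_1$. Every $x$ near $o$ is therefore collinear with $q_1$ and a point $z$ of this hypersurface. Then \eqref{system} holds with $w=\pi_2(z)$ and $w'=\pi_0(z)$.

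\emph{Step 2: if $\eps_k\to0$, $\Psi_{\eps_k}(\xi_k)\in S_{\eps_k}$ and $\xi_k\to\xi$ in $\RP^n$, then $X_0X_2\ge0$ at $\xi$.}
After passing to a subsequence, all auxiliary points in \eqref{system}, including the intermediate points of the chains, converge in $\RP^n$. Each triple contains one of the points $q_j$. By Lemma \ref{limit}, the limits satisfy \eqref{system} with $x=\xi$ and with collinearity understood in $\RP^n$. Moreover, $w\in\ell_0$ and $w'\in\ell_2$.

In $\RP^n$, if $y\to_iy'$ and $y'\notin Z_i$, then $y$ lies in the span of $y'$ and $Z_i$. To see this, go backwards along the chain. If $y_j$ lies in the span of $y'$ and the points of \eqref{list} after the $j$-th one, then it differs from the $j$-th point. So $y_{j-1}$ lies on the line that joins $y_j$ to the $j$-th point.

Write $z=[Y_0:\dots:Y_n]$, $w=[a:b:b:0:\dots:0]$ and $w'=[a':a':b':0:\dots:0]$. The three chains give
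$$
(Y_0,Y_1)\in\R(a,b),\qquad (a,b)\in\R(a',b'),\qquad (Y_1,Y_2)\in\R(a',b').
$$
Hence $Y_0Y_2=Y_1^2$. In particular $z\ne q_1$, so $\xi$ lies on the line through $q_1$ and $z$. Thus at $\xi$ the pair $(X_0,X_2)$ is a multiple of $(Y_0,Y_2)$, and $X_0X_2\ge0$.

\emph{Step 3.}
The point at infinity of the line $q_0q_2$ is $[1:0:-1:0:\dots:0]$. It lies in the open set $\{X_0X_2<0\}$. By rotating the simplex we can obtain any point at infinity in this way. So there are finitely many simplices whose sets $\{X_0X_2<0\}$ cover the hyperplane at infinity. Let $S'_\eps$ be the intersection of the corresponding sets $S_\eps$. It is constructible, and $o$ is an interior point of it.

Suppose that for a sequence $\eps_k\to0$ there are points $\Psi_{\eps_k}(\xi_k)\in S'_{\eps_k}$ at distance at least $\delta$ from $o$. Then $|\xi_k|\ge\delta/\eps_k$, and a subsequence of $\xi_k$ converges to a point at infinity. This contradicts Step 2. So $S'_\eps$ is the required set for small $\eps$. \qed

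\subsection{The bijection is a homeomorphism}

\begin{Lemma}\label{homeo}
Under the assumptions of Theorem \ref{th2}, $f$ is a homeomorphism, and it takes minimizing segments onto geodesic segments.
\end{Lemma}

\noindent{\bf Proof.}
The collinear triples form a $\sigma$-compact subset of $N^3$. Indeed, this subset is the image of $TN\times\R^2$ under the map $(x,v,s,t)\mapsto(x,\exp_xsv,\exp_xtv)$. Finite products, finite intersections and projections preserve $\sigma$-compactness, so constructible subsets of $N$ are $\sigma$-compact. Since $f$ preserves collinearity in both directions, preimages of constructible sets are constructible.

By Lemma \ref{small}, every open set $O\subset M$ is a countable union of constructible sets. So $f^{-1}(O)$ is a countable union of closed sets, and hence differs from its interior by a meager set. Letting $O$ run through a countable base, we see that the set $\mathcal C$ of continuity points of $f$ has meager complement.

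Now let $x\in N$ be arbitrary, and let $x_k\to x$. In a convex ball around $x$ choose $b\in\mathcal C$ with $b\ne x$. The line extending the segment $xb$ is meager, so we can choose $b'\in\mathcal C$ in the same ball and off this line.

Let $a$ be the midpoint of $xb$, and put $b_k=\exp_a(-\exp_a^{-1}x_k)$. Then $x_k,a,b_k$ are collinear and $b_k\to b$, so $f(b_k)\to f(b)\neq f(a)$. For large $k$, the line $L_k$ through $f(a)$ and $f(b_k)$ contains $f(x_k)$. These lines converge to the line $L$ through $f(a)$ and $f(b)$, which contains $o:=f(x)$. In the same way, $b'$ gives lines $L_k'\ni f(x_k)$ that converge to a line $L'\ni o$. We have $L'\ne L$, because $f(b')\in L'\setminus L$.

Suppose that $d(o,f(x_k))\ge\delta>0$ along a subsequence. We apply Lemma \ref{angle} to $y_k=f(x_k)$ and to points of $L_k$ converging to $o$. It shows that the directions from $o$ to $f(x_k)$ converge, up to sign, to the direction of $L$. Likewise they converge to the direction of $L'$, which is a contradiction. Thus $f$ is continuous.

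By invariance of domain, $\dim N\le n$. By Baire's theorem, the image of some compact ball has interior points, and $f^{-1}$ is continuous on this image; so $n\le\dim N$. Hence $f$ is open, and therefore a homeomorphism. Finally, $f$ takes a minimizing segment onto an arc contained in a line of $M$, that is, onto a segment. \qed

\subsection{A homeomorphism that preserves segments is smooth}

Differentiability of projective transformations was studied by Brickell \cite{Brickell}, and we claim no novelty for the next lemma. For completeness we prove it, by an argument familiar from the theory of webs.

\begin{Lemma}\label{smooth}
Let $f$ be a homeomorphism between Riemannian manifolds of dimension $n\ge2$ that takes minimizing segments onto geodesic segments. Then $f$ is a diffeomorphism.
\end{Lemma}

\noindent{\bf Proof.}
Fix a point $x$ and a convex ball around it whose image lies in a convex ball around $f(x)$. Take points $q_0,\dots,q_n\ne x$ in the first ball. Let $V_i$ and $\bar V_i$ be the radial fields of $q_i$ and of $f(q_i)$. We choose the points so that any $n$ of the vectors $V_i(x)$ are linearly independent, and so are any $n$ of the vectors $\bar V_i(f(x))$. This is possible because each of the two conditions defines an open dense set of tuples $(q_0,\dots,q_n)$.

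Near $x$, the map $f$ takes trajectories of $V_i$ to trajectories of $\bar V_i$. Since $f$ is continuous, the uniqueness in Lemma \ref{chain} shows that $f$ intertwines the corresponding chain projections.

For $i=1,\dots,n$ let $\ell_i$ be the trajectory of $V_i$ through $x$, parametrized by arclength from $x$. Let $s_i$ be the chain projection onto $\ell_i$ along the fields $V_j$ with $j\ne0,i$. Since $ds_i(V_j)=\delta_{ij}$ at $x$ for $i,j\geq 1$, the functions $s_1,\dots,s_n$ are local coordinates. We construct coordinates near $f(x)$ in the same way. In these coordinates
$$
f(s_1,\dots,s_n)=(f_1(s_1),\dots,f_n(s_n)),
$$
where the $f_i$ are continuous and strictly monotone, and $f_i(0)=0$.

Let $H(s_1,s_2)$ be the restriction to the plane $s_3=\dots=s_n=0$ of the chain projection onto $\ell_1$ along $V_0,V_3,\dots,V_n$. Let $\bar H$ be its counterpart near $f(x)$. By the choice of the points $q_i$, both partial derivatives of $H$ and of $\bar H$ are nonzero near the origin. We have
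\begin{equation}\label{web}
f_1(H(s_1,s_2))=\bar H(f_1(s_1),f_2(s_2)).
\end{equation}

A monotone function is differentiable almost everywhere. So, given a small $h$, we can solve $H(s_1,s_2)=h$ with small $s_1,s_2$ in such a way that $f_1$ is differentiable at $s_1$. Varying $s_1$ in \eqref{web}, we see that $f_1$ is differentiable at $h$. Thus $f_1$ is differentiable everywhere near $0$, and \eqref{web} gives
$$
f_1'(H(0,s_2))=f_1'(0)\,\frac{\partial_1\bar H(0,f_2(s_2))}{\partial_1H(0,s_2)} .
$$
Here $s_2$ is a smooth function of $h=H(0,s_2)$, and $f_2(s_2)$ is a smooth function of $f_1(h)=\bar H(0,f_2(s_2))$. So $f_1$ solves an ordinary differential equation with smooth right-hand side, and is therefore smooth. Moreover $f_1'(0)\ne0$, since otherwise $f_1$ would be constant near $0$. The same argument applies to $f_2,\dots,f_n$. \qed

\subsection{Proof of Theorem \ref{th2} and of Corollaries \ref{cor1} and \ref{cor2}}

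Let $f$ be as in Corollary \ref{cor2}. By Lemma \ref{smooth} it is a diffeomorphism. The push-forward $\bar g$ of the metric of $N$ is complete and geodesically equivalent to the metric $g$ of $M$. By Theorem \ref{th1}, $f$ is affine. This proves Corollary \ref{cor2}, and Theorem \ref{th2} follows from it by Lemma \ref{homeo}.

In the situation of Corollary \ref{cor1}, the metric $\bar g$ is parallel with respect to $g$. By irreducibility it is a constant multiple of $g$, so $f$ is a homothety. A complete manifold that admits a non-isometric homothety onto itself is flat \cite[Chapter VI, \S3]{KN}, and a simply connected flat manifold of dimension $n\geq 2$ is reducible. So $f$ is an isometry if $N=M$. \qed

\begin{thebibliography}{99}

\bibitem{Brickell} F. Brickell, \emph{On the differentiability of affine and projective transformations}, Proc. Amer. Math. Soc. {\bf 16} (1965), 567--574.

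\bibitem{Darboux} G. Darboux, \emph{Sur le th\'eor\`eme fondamental de la g\'eom\'etrie projective}, Math. Ann. {\bf 17} (1880), 55--61.

\bibitem{DLN} R. Dickmann, P. Lideros, A. Narayanan, \emph{Geodesic-preserving bijections of the Thurston geometries}, arXiv:2510.25585.

\bibitem{Green} L. W. Green, \emph{A theorem of E. Hopf}, Michigan Math. J. {\bf 5} (1958), 31--34.

\bibitem{HMS} K. Heil, A. Moroianu, U. Semmelmann, \emph{Killing and conformal Killing tensors}, arXiv:1512.03734.

\bibitem{IK} J. Itoh, K. Kiyohara, \emph{The cut loci on ellipsoids and certain Liouville manifolds}, Asian J. Math. {\bf 14} (2010).

\bibitem{Jeffers} J. Jeffers, \emph{Lost theorems of geometry}, Amer. Math. Monthly {\bf 107} (2000), 800--812.

\bibitem{KM} V. Kiosak, V. S. Matveev, \emph{Complete Einstein metrics are geodesically rigid}, Comm. Math. Phys. {\bf 289} (2009), 383--400; arXiv:0806.3169.

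\bibitem{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry}, Vol.~I, Interscience, 1963.

\bibitem{LC} T. Levi-Civita, \emph{Sulle trasformazioni delle equazioni dinamiche}, Ann. di Mat. (2) {\bf 24} (1896), 255--300.

\bibitem{M03} V. S. Matveev, \emph{Hyperbolic manifolds are geodesically rigid}, Invent. Math. {\bf 151} (2003), 579--609.

\bibitem{M07} V. S. Matveev, \emph{Proof of the projective Lichnerowicz--Obata conjecture}, J. Differential Geom. {\bf 75} (2007), 459--502.

\bibitem{M16} V. S. Matveev, \emph{Projectively invariant objects and the index of the group of affine transformations in the group of projective transformations}, arXiv:1604.01238.

\bibitem{MT} V. S. Matveev, P. J. Topalov, \emph{Trajectory equivalence and corresponding integrals}, Regul. Chaotic Dyn. {\bf 3} (1998), no.~2, 30--45.

\bibitem{RC} D. Roy Chowdhury, \emph{Bijections on strictly convex sets and closed convex projective surfaces that preserve complete geodesics}, arXiv:2209.04896.

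\bibitem{Salzmann} H. Salzmann, \emph{Topological planes}, Adv. Math. {\bf 2} (1967), 1--60.

\bibitem{SvL} J. Shulkin, W. van Limbeek, \emph{The fundamental theorem of affine geometry on tori}, arXiv:1612.05819.

\bibitem{Sinjukov} N. S. Sinjukov, \emph{Geodesic mappings of Riemannian spaces} (in Russian), Nauka, Moscow, 1979.

\bibitem{St} S. Stepanov, \emph{Liouville-type theorems for some classes of complete Riemannian almost product manifolds and for special mappings of complete Riemannian manifolds}, arXiv:1607.06266.

\bibitem{ST} S. Stepanov, I. Tsyganok, \emph{Geometry in the large on Hadamard manifolds}, arXiv:2205.00332.

\bibitem{Zeghib} A. Zeghib, \emph{On discrete projective transformation groups of Riemannian manifolds}, arXiv:1304.6812.

\end{thebibliography}
\end{document}
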